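\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\tB}{\mathtt B}
\newcommand{\hW}{\widehat W}
\newcommand{\hR}{\widehat{\mathsf R}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gep}{\varepsilon}
\newcommand{\gp}{\varphi}

\begin{document}

\title[Heisenberg chain with dilute disorder]{Infinite randomness scaling for the Heisenberg chain: the dilute disorder case}
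\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spin $1/2$ antiferromagnetic Heisenberg chain in which each exchange coupling is altered, independently, with probability $p$. The altered couplings may be arbitrarily close to the pure one. We prove that for every sufficiently small $p>0$ the chain follows the infinite randomness laws predicted by D.~S.~Fisher. The logarithms of the spin gap and of the end-to-end correlation, divided by $\sigma\sqrt L$, converge to explicit Brownian functionals, and the susceptibility is asymptotic to $\sigma^2\beta/(4\log^2\beta)$. Moreover $\sigma\sim\sqrt p\,\log(1/p)$ as $p\to0$. These laws are the interacting counterpart of the logarithmic singularity of the Lyapunov exponent of balanced Ising transfer matrices. Along the way we prove, for this chain, the prediction of Kane--Fisher and Eggert--Affleck that a single altered bond cuts the system at large scales.

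\bigskip
\noindent\emph{AMS subject classification (2020 MSC)}: 82B44, 60K37, 60K35, 82B28
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background}
The random matrix
\begin{equation}\label{eq:M}
\begin{pmatrix}1&\gep\\ \gep Z&Z\end{pmatrix},\qquad \bbE[\log Z]=0,
\end{equation}
is the transfer matrix of the Ising chain in a centered random field. Through the free fermion solution it also describes the critical points of the McCoy--Wu model and of the random quantum Ising chain. G.~Giacomin and R.~L.~Greenblatt \cite{GG} proved that, for a large class of laws of $Z$, its Lyapunov exponent is $\kappa_1/(\log(1/\gep)+\kappa_2)$ up to a power of $\gep$. The hypotheses were later weakened in \cite{CGGH}. Differentiating the leading term in $\log\gep$ gives a density of domain walls $\kappa_1/\log^2\gep$. In the quantum chain $\gep$ is an energy, so a length $L$ corresponds to an energy $\exp(-c\sqrt L)$.

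Physicists attribute this behavior to an \emph{infinite randomness} fixed point of the renormalization group. They expect that it does not depend on free fermions and that it attracts even weakly disordered systems. The model for which the theory was first proposed is the Heisenberg antiferromagnet
\begin{equation}\label{eq:H}
\cH_L=\sum_{i=0}^{L-1}J_i\,\bS_i\cdot\bS_{i+1},
\end{equation}
where $\bS_i=(S^1_i,S^2_i,S^3_i)$ are spin $1/2$ operators and the $J_i>0$ are IID. Ma, Dasgupta and Hu \cite{MDH} introduced a decimation procedure for \eqref{eq:H}. Fisher \cite{F} solved it and predicted a \emph{random singlet phase}, in which the density of free spins at inverse temperature $\beta$ is of order $1/\log^2\beta$. The expectation that weak disorder suffices rests on a perturbative argument \cite{DF}, and it has been debated on numerical grounds \cite{HSW,LR}.

There is no product of small matrices behind \eqref{eq:H}, and the decimation is not even approximately valid when the disorder is weak. We prove Fisher's laws for the spin gap, the end-to-end correlation and the susceptibility in such a weak disorder regime.

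\subsection{The main result}
Fix a probability $\nu$ with compact support in $(0,\infty)$ and $\nu(\{1\})=0$. The couplings are IID with law
\begin{equation}
(1-p)\,\delta_1+p\,\nu .
\end{equation}
Bonds with $J_i\ne1$ are called \emph{impurities}. One can take $\nu=\delta_\gamma$ with $\gamma\neq 1$ as close to $1$ as one wishes.

For $L$ odd the ground state of $\cH_L$ is unique and has total spin zero \cite{LM}. Let $\Delta_L$ be the \emph{spin gap}, that is the distance from the ground state energy to the lowest level with nonzero total spin. Let $C_L=-\langle\bS_0\cdot\bS_L\rangle$ in the ground state. The susceptibility is
\begin{equation}\label{eq:chi}
\chi(\beta)=\lim_{L\to\infty}\frac\beta L\,\bbE\Big\langle\Big(\sum_{x=0}^LS^3_x\Big)^2\Big\rangle_{\beta,L}.
\end{equation}
Our estimates control both the lower and the upper limit in \eqref{eq:chi}, so we never use that they coincide.

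\begin{theorem}\label{th:main}
There exists $p_0=p_0(\nu)>0$ such that for every $p\in(0,p_0)$ there is $\sigma\in(0,\infty)$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item Let $\tB$ be a standard Brownian motion and $\sR=\max_{0\le s\le t\le1}(\tB_t-\tB_s)$. As $L\to\infty$ along odd integers,
\begin{equation}
\frac1{\sigma\sqrt L}\big(-\log\Delta_L,\,-\log C_L\big)\longrightarrow(\sR,\,\sR-\tB_1)\quad\text{in law}.
\end{equation}
\item As $\beta\to\infty$,
\begin{equation}
\chi(\beta)\sim\frac{\sigma^2\beta}{4\log^2\beta}.
\end{equation}
\end{enumerate}
Moreover $\sigma\sim\sqrt p\,\log(1/p)$ as $p\to0$.
\end{theorem}

The limit in (1) is the one found by Fisher and Young \cite{FY} for the quantum Ising chain. For free fermions $\sigma^2$ is the variance of $\log J$, which is of order $p$. Here the interaction produces an additional factor $\log^2(1/p)$, and the leading order does not depend on $\nu$. The reason is the behavior of a single impurity.

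\begin{theorem}\label{th:one}
Let $L=2r+1$, $J_r=\gamma$ and $J_i=1$ for $i\neq r$. If $\gamma<1$ and $r\to\infty$ along even integers, or if $\gamma>1$ and $r\to\infty$ along odd integers, then $\Delta_L=L^{-2+o(1)}$.
\end{theorem}

Without the impurity the gap is of order $1/L$. So any impurity splits the chain into two halves, each carrying a spin $1/2$, whose residual coupling is negligible at scale $L$. This is the prediction of Eggert and Affleck \cite{EA}, which is the spin chain version of that of Kane and Fisher \cite{KF}.

\subsection{A first look at the proof}
We represent \eqref{eq:H} by a planar percolation model with two colors, and we proceed in three stages.
\begin{enumerate}[leftmargin=*]
\item An exact commutation relation shows that a long interface spends only a logarithmic time next to an impurity. If both colors could cross the impurity at all scales, this time would be at least the square of a logarithm. So one color is blocked. A second use of the same relation gives the blocking exponent.
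\item At the typical distance $\ell\approx1/p$ between impurities, each impurity acts like a coupling of size $1/\ell$, on an even or an odd bond at random. The effective disorder is therefore of size $\log\ell$.
\item A multiscale induction shows that the chain then behaves, at all larger scales, like a free fermion chain with renormalized couplings. The alternating sums of their logarithms converge to a Brownian motion.
\end{enumerate}

\subsection{More on the approach: why the errors do not accumulate}
Every decimation makes an error in the logarithms of the couplings. Adding these errors gives a quantity of order $L$, whereas the signal is of order $\sqrt L$. For this reason we do not compute the renormalized couplings from those of the previous scale. We \emph{define} them, at every scale, as probabilities of crossing events in the true system.

Two facts make this possible. First, the probability of one such crossing depends on boundary conditions only through a bounded factor. Second, when the time scales are well separated, neighboring crossings are so rarely simultaneous that rough bounds suffice for them. As a result the old error is paid only at the two ends of an interval. The link with \eqref{eq:M} appears in Appendix~\ref{sec:ising}, where the coarse grained system is estimated through the free fermion solution of the Ising chain.

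\subsection{Limitations, more on the literature and organization of the paper}

\subsubsection{What is not proved}
The random singlet phase is expected for every nondegenerate law of the couplings. Theorem~\ref{th:main} does not cover a small variance spread over all the bonds, nor a given $\nu$ with $p$ of order one. We also do not treat disorder averaged correlations in the bulk.

\subsubsection{Earlier work and borrowed ideas}
Published mathematical results on infinite randomness scaling include \cite{GG,CGGH,CGH} for the random field Ising chain and \cite{KV,MS} for one-particle operators. The loop representation is due to Aizenman and Nachtergaele \cite{AN}. The crossing estimates for the pure chain are due to Duminil-Copin, Li and Manolescu \cite{DLM}.

The operator $Y$ of Lemma~\ref{th:id} is the Yangian generator of the pure chain \cite{Be}. The identities it yields are close to those obtained from parafermionic observables in \cite{DC,BDS}, and the logarithm they produce was predicted in \cite{AQ}. The coupling in Lemma~\ref{th:mix} follows the flower domain method of \cite{DM}. The thinning in Lemma~\ref{th:scaffold} is in the spirit of \cite{LSS}, and the treatment of bad intervals is modeled on the multiscale analysis of \cite{vDK}.

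\subsubsection{Organization}
Section~\ref{sec:loop} introduces the loop model and the exact identities. Section~\ref{sec:one} treats one impurity. In Section~\ref{sec:pot} we state two coarse graining estimates, Propositions~\ref{th:start} and~\ref{th:step}, and deduce Theorem~\ref{th:main}. These two propositions are proved in Section~\ref{sec:cg}.

The positive constants $c$ and $C$ may change from line to line. They may depend on $\nu$ but not on $p$. Lengths are rounded to integers without comment.

\section{The underlying loop model}\label{sec:loop}

\subsection{About the representation}
The \emph{line} $x\in\bbZ$ is $\{x\}\times\bbR$, and the vertical coordinate is called time. The \emph{column} $i$ is the strip between the lines $i$ and $i+1$. It has \emph{color} $(-1)^i$. A configuration is a locally finite set of \emph{cuts}. A cut on column $i$ interrupts this column and joins the columns $i\pm1$, whose color it carries.

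An \emph{$s$-path}, $s=\pm$, runs along columns and cuts of color $s$. Paths of opposite colors cannot cross. A box is crossed horizontally by an $s$-path if and only if it is not crossed vertically by a $(-s)$-path. For an interval $I$ with integer endpoints we set
\[
H^s(I,t)=\{I\times[0,t]\text{ is crossed horizontally by an $s$-path}\}.
\]
The boundaries between the two colors form \emph{loops}, which follow the lines and turn back at the cuts. We write $D_r(z)$ for the square of side $2r$ centered at $z$, and $D_r=D_r(0)$.

On the cylinder $[0,L]\times(\bbR/\beta\bbZ)$ take Poisson cuts of intensity $J_i/2$ and weight them by $2^{\#\text{loops}}$. Call $\mu$ the resulting probability. The law of the spins $S^3$ is obtained by orienting the loops at random \cite{AN,ADW}. In particular, for imaginary times,
\begin{equation}\label{eq:rep}
\begin{split}
\langle S^3_x(s)S^3_y(t)\rangle&=\tfrac14(-1)^{x-y}\,\mu\big((x,s)\text{ and }(y,t)\text{ lie on the same loop}\big),\\
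\big\langle(\textstyle\sum_xS^3_x)^2\big\rangle&=\tfrac14\,\mu[\text{number of loops winding around the cylinder}].
\end{split}
\end{equation}

This is a continuum random-cluster measure with cluster weight $4$. We call an event \emph{increasing} if it is favored by the color $+$. We use freely the FKG inequality, the domain Markov property and the monotonicity in the boundary conditions \cite{AN,ADW,Gr}. Lowering $J_i$ favors the color of column $i$, and raising it favors the other color. The conditional intensity of cuts is always between $J_i/4$ and $J_i$. Explorations can be carried out on the usual approximation with discrete time, and the resulting inequalities pass to the limit.

For a box $B$, let $\mu^s_B$ be the measure that is wired for the color $s$ and free for $-s$. This boundary condition is the most favorable to $s$, and we say that the boundary \emph{has color $s$}. We write $\mu^s_I$ when $B=I\times\bbR$. For $L$ odd the ground state corresponds to $\mu^-_{[0,L]}$.

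We rely on the following theorem for the pure chain \cite[Th.~1.4 and Sec.~5]{DLM}.

\smallskip
\noindent\textbf{(RSW)} \emph{Let $J\equiv1$ and $M\ge1$. There is $c>0$ such that, for $r\ge2$, a rectangle with sides in $[r,Mr]$ is crossed in a prescribed direction by a prescribed color with probability at least $c$, conditionally on any configuration at distance $r/M$ or more from it.}
\smallskip

As usual, it follows that crossings of long rectangles in the long direction are exponentially unlikely. By exploring the crossing clusters one at a time, it also follows that the number of loops crossing an annulus of fixed shape has bounded mean.

We shall also use \emph{shielding}. Let $E$ be increasing. Suppose that, given the configuration on the support of $E$, this support is separated from $\partial B$ by $-$ paths with probability at least $c$. Conditioning on the outermost such paths gives
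\begin{equation}\label{eq:shield}
c\,\mu^+_B(E)\le\mu^-_B(E).
\end{equation}
The same holds with the colors exchanged.

Finally we relate the spin gap to crossings. Let $L$ be odd. A vertical $+$ crossing of $[0,L]\times[0,t]$ produces a loop that visits both times $0$ and $t$. By \eqref{eq:rep} this has probability at most $(L+1)^2e^{-t\Delta_L}$. Hence
\begin{equation}\label{eq:gapup}
\mu^-_{[0,L]}\big(H^-([0,L],t)\big)\le\tfrac12\quad\Longrightarrow\quad\Delta_L\le t^{-1}\log\big(2(L+1)^2\big).
\end{equation}
Conversely, a horizontal $-$ crossing excludes winding loops, and by \eqref{eq:rep} these have probability of order $e^{-\beta\Delta_L}$ as $\beta\to\infty$. Hence
\begin{equation}\label{eq:gaplow}
\mu\big(H^-([0,L],t)\,\big|\,\text{cuts at other times}\big)\ge\theta\quad\Longrightarrow\quad\Delta_L\ge\theta/t .
\end{equation}

\subsection{Looking from a wall: two exact identities}
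For $a<b$ even, the ground states of the chain on $[a,b]$ correspond to the strip whose left boundary has color $-$ and whose right boundary has color $+$. There is then exactly one infinite loop, the \emph{interface}. Let $q_x$ be the probability that it passes through $(x,0)$.

\begin{lemma}\label{th:id}
\begin{enumerate}[leftmargin=*]
\item For all couplings and all even $a<b$,
\begin{equation}\label{eq:id1}
\sum_{i=a}^{b-1}(-1)^iJ_i\,(q_i+q_{i+1})=0 .
\end{equation}
\item Let $J\equiv1$, $L$ odd, $0\le x<L$ and $z=(x+\frac12,0)$. Under $\mu^-_{[0,L]}$, let $\cN(z)$ be the number of loops that surround $z$, and let $s_y(t)$ be the probability that the loop through $(y,t)$ is one of them. Then
\begin{equation}\label{eq:id2}
\int_\bbR\big(s_0(t)+s_L(t)\big)\dd t=4\,\mu^-_{[0,L]}[\cN(z)].
\end{equation}
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.}
Put $Y=\sum_{y<y'}(S^1_yS^2_{y'}-S^2_yS^1_{y'})$. The operator $\bS_j\cdot\bS_{j+1}$ commutes with $\bS_j+\bS_{j+1}$. So it commutes with the sum of all the terms of $Y$ other than $(y,y')=(j,j+1)$. A computation with two spins then gives
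\begin{equation}\label{eq:comm}
2\mathrm i\,[\cH,Y]=\sum_jJ_j\,(S^3_j-S^3_{j+1}).
\end{equation}
In the ground state on $[a,b]$ with $\sum_yS^3_y=1/2$ we have $\langle S^3_y\rangle=(-1)^yq_y/2$. The commutator has zero expectation, and this is \eqref{eq:id1}.

For (2) let $\Phi^k=\sum_{y\le x}S^k_y$ and let $E$ be the ground state energy. The right-hand side of \eqref{eq:comm} is now $S^3_0-S^3_L$. Therefore
\[
\int_\bbR\big\langle(S^3_0-S^3_L)\,e^{-|t|(\cH-E)}\,\Phi^3\big\rangle\dd t=-2\mathrm i\,\langle[Y,\Phi^3]\rangle=2\big\langle(\Phi^1)^2+(\Phi^2)^2\big\rangle=4\big\langle(\Phi^3)^2\big\rangle,
\]
where the last two steps use that the total spin is zero. Only the loops that surround $z$ contribute to $\Phi^3$, each by $\pm1/2$. So the left-hand side is $\frac14\int(s_0+s_L)$ and the right-hand side is the mean of $\cN(z)$.
\qed

\medskip
Consider the pure chain to the right of a \emph{wall}, that is a vertical boundary, of color $-$. Moving the wall by one unit if necessary, we may assume that it is the line $0$. Let $\pi(r,R)$ be the probability that a $+$ path crosses the right half of $D_R\setminus D_r$, maximized over the boundary conditions away from the wall. We set $\pi(r,R)=1$ if $R<2r$.

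\begin{lemma}\label{th:wall}
Let $J\equiv1$.
\begin{enumerate}[leftmargin=*]
\item For $2\le r\le R/2$ we have $\pi(r,R)\le C(r/R)\log(R/r)$.
\item There is $\delta>0$ with the following property. Let $X$ be the set of integers $k\in[0,x]$ such that column $0$ has no cut during $[k,k+1]$ and a $+$ path joins $(0,k)$ to the line $\delta x$ inside $D_x(0,k)$. For large $x$,
\[
\mu^-_{[0,2x]\times[-2x,3x]}(X\ne\emptyset)\ge c/\log^2x .
\]
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.}
First, $\mu^-_{[0,L]}[\cN(z)]\asymp\log x$ for large $x$, uniformly in $L\ge2x+1$. The lower bound follows from (RSW) with circuits of alternating colors. For the upper bound, cover the segment from the wall to $z$ by $O(\log x)$ squares, each of size comparable to its distance from the nearer end. A loop surrounding $z$ meets one of the squares, so it crosses an annulus around that square or passes through one of a bounded number of points near the ends.

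In the half-plane measure $\lim_L\mu^-_{[0,L]}$, let $a(x)$ be the probability that the $+$ cluster of the origin reaches $\partial D_x$. Let $b(x)$ be the supremum over $t$ of the probability that it reaches $D_{x/4}(x,t)$. At a constant cost we can add a $+$ circuit around this square. The loop through the origin then surrounds the whole square. So \eqref{eq:id2} and time invariance give $b(x)\le C(\log x)/x$.

Next take $L=2x+1$, so that $s_0=s_L$. Each slab of duration $x$ has a horizontal $-$ crossing with conditional probability at least $c$. Hence $s_0(t)\le Ca(x)e^{-c|t|/x}$, and \eqref{eq:id2} gives $a(x)\ge c(\log x)/x$.

A cluster that reaches $\partial D_x$ without reaching the line $\delta x$ inside $D_x$ must cross a thin rectangle outside $D_{x/2}$. This has probability at most $Ce^{-c/\delta}a(x/2)$. Thus
\[
a(x)\le(C/\delta)\,b(\delta x)+Ce^{-c/\delta}a(x/2).
\]
With $\delta$ small, induction gives $a(x)\le C(\log x)/x$. With $\delta$ smaller still, the last term is at most $a(x)/2$. We conclude that $a(x)\asymp b(x)\asymp(\log x)/x$. We also conclude that the line $\delta x$ is reached inside $D_x$ with probability at least $a(x)/2$.

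For (1) we may assume that $r$ is large and $R\ge100r$. Shield with $-$ half-circuits in $D_{2r}\setminus D_r$ and in $D_R\setminus D_{R/2}$, and move the wall to the line $-8r$. This bounds $\pi(r,R)$ by $C$ times the probability, in the new half-plane, that $D_{2r}$ is joined to $\partial D_{R/2}$. Add a $+$ circuit in $D_{4r}\setminus D_{2r}$ and a connection from a suitable point of the wall to $D_{2r}$. The FKG inequality gives $\pi(r,R)\,b(8r)\le Ca(R/8)$, and (1) follows.

For (2), shielding and FKG show that $|X|$ has mean at least $c\log x$. If $k,k'\in X$ and $d=|k-k'|$, then three disjoint half-annuli are crossed. By (1), the second moment of $|X|$ is at most
\[
C\log x+Cx\sum_{1\le d\le x}\pi(2,d/2)^2\,\pi(2d,\delta x)\le C\log^4x .
\]
The Cauchy--Schwarz inequality completes the proof.
\qed

\section{One impurity: the proof of Theorem~\ref{th:one}}\label{sec:one}

In this section there is a single impurity, with coupling $\gamma\ne1$. By symmetry we assume that it favors the color $+$ and that its column is adjacent to the line $0$. By monotonicity (RSW) still holds for the color $+$. Set
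\[
\gp(r,t)=\mu^-_{[-r,r]\times[-t,2t]}\big(H^-([-r,r],t)\big).
\]

\begin{proposition}\label{th:imp}
For every $\eta>0$ there is $r_*$ such that, for $t\ge r\ge r_*$,
\begin{equation}\label{eq:imp}
\gp(r,t)\le t\,r^{-2+\eta}\qquad\text{and}\qquad\mu^+_{[-2r,2r]\times[-r,2r]}\big(H^-([-r,r],r)\big)\ge r^{-1-\eta}.
\end{equation}
The same $r_*$ can be used for all $\gamma$ in a compact subset of $(0,\infty)\setminus\{1\}$.
\end{proposition}

\noindent\emph{Proof of Theorem~\ref{th:one}.}
In both cases the impurity favors $+$. Apply \eqref{eq:gapup} with $t=r^{2-\eta}/2$, and \eqref{eq:gaplow} with $t=3r$ and $\theta=r^{-1-\eta}$.
\qed

\medskip
The first step towards Proposition~\ref{th:imp} is qualitative.

\begin{lemma}\label{th:soft}
For every $M\ge1$ we have $\liminf_{r\to\infty}\gp(r,Mr)=0$.
\end{lemma}

\noindent\emph{Proof.}
Apply \eqref{eq:id1} on $[-n,n]$ with $n$ even. The sum telescopes, and Lemma~\ref{th:wall}(1) gives
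\[
|1-\gamma|\,q_0\le|q_{-n}-q_n|\le\pi(2,n/2)\le C(\log n)/n .
\]
So the mean length of the intersection of the interface with $\{0\}\times[-n,n]$ is $O(\log n)$. We show that if the lemma fails, then this mean is at least $c\log^2n$.

If the lemma fails, shielding with $+$ circuits shows that $H^-([-r/2,r/2],Mr)$ has probability at least $c$ for all large $r$, under any boundary condition on $[-r,r]\times[-Mr,2Mr]$. Extending this crossing in the pure regions, we get (RSW) for horizontal $-$ crossings through the line $0$ as well.

We use this as follows. A \emph{tube} is a chain of boundedly many rectangles of comparable sizes that crosses the line $0$ only horizontally. Suppose that the boundary of a domain has color $s$ wherever it comes near the tube. Then, with probability at least $c$, some curve runs along the tube and is an $s$-path as long as it stays in the domain.

A \emph{corridor of size $r$} is, up to a time translation, a domain of the following kind. Its boundary consists of a $+$ path and a $-$ path issued from a common point, possibly at infinity, and of a segment of the line $r$. One of the paths ends with a horizontal crossing of $[-r,r]\times[r,2r]$, and the other with one of $[-r,r]\times[-2r,-r]$. The region $\cQ$ between these two crossings belongs to the domain. The boundary condition on the segment is arbitrary.

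Follow the interface from the common point until it reaches the segment. Let $f(r)$ be the infimum, over corridors of size $r$, of the mean length of its intersection with the line $0$ inside $\cQ$. The interface must reach this line. When it first does so, it follows the line for a unit time with probability at least $c$. Hence $f(r)\ge c$. We claim that
\begin{equation}\label{eq:f}
f(r)\ge c\sum_{j\ge1:\ 10^{-j}r\ge C}f(10^{-j-2}r).
\end{equation}

Let $\varrho=10^{-j}r$ and $\varrho'=\varrho/100$. Explore the interface until it first reaches the line $-\varrho$ inside $\cQ$, at a point $(-\varrho,t)$. We have $|t|\le r/2$ with probability at least $c$. Indeed this is forced by two paths that leave the two boundary paths near the line $-r/2$ and then run to the right near the times $\pm r/4$.

The part of $\cQ$ to the right of the line $-\varrho$ is still unexplored. If $|t|\le r/2$, draw in it the polygonal arc with vertices
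\[
(-\varrho,t),\ \ (\varrho,t),\ \ (\varrho,t+2\varrho),\ \ (-\tfrac\varrho2,t+2\varrho),\ \ (-\tfrac\varrho2,t+4\varrho),\ \ (r,t+4\varrho).
\]
It splits the unexplored domain into two parts. Apart from the arc and the segment, the boundary of each part has a single color.

On each side take a tube at distance between $\varrho'$ and $2\varrho'$ from the arc. The tube starts at the line $\varrho'$ beside the last edge, follows the arc backwards, and winds around $(-\varrho,t)$ until it enters the other part. With probability at least $c$, each tube contains a path of the corresponding color attached to the boundary. Reveal the outermost such paths. They bound a corridor of size $\varrho'$ centered at $(0,t+4\varrho)$.

They also force the first visit of the interface to the line $0$ inside $\cQ$ to occur within $2\varrho'$ of time $t$. So the visits counted by the new corridor lie between $3\varrho$ and $5\varrho$ above that first visit. These ranges are disjoint for different $j$, which proves \eqref{eq:f}.

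Using \eqref{eq:f} twice gives $f(r)\ge c\log^2r$. Two paths issued from the walls of $[-n,n]$ create a corridor of size $n/10$ with probability at least $c$. This gives the contradiction.
\qed

\medskip
\noindent\emph{Proof of Proposition~\ref{th:imp}.}
We first show that, for $2\le r\le t$ and $100t\le R\le T$,
\begin{equation}\label{eq:rec}
\gp(R,T)\le C\,\frac Tt\,\gep\Big[\Big(\frac tR\log\frac Rt\Big)^2+\frac Tt\,\gep\Big],\qquad\gep:=\gp(r,2t)+Ce^{-ct/r}.
\end{equation}
Call $k$ \emph{bad} if $[-r,r]\times[kt,(k+2)t]$ has a horizontal $-$ crossing, or if $[-r,r]\times[kt,(k+1)t]$ has no horizontal $+$ crossing. Given the outside of $[-2r,2r]\times[(k-2)t,(k+4)t]$, this has probability at most $\gep$. We consider the $k$ with $-T/2\le kt\le3T/2$.

Along a run of good indices there is a vertical $+$ crossing of $[-r,r]$. So $H^-([-R,R],T)$ requires a bad index. Two bad indices at distance more than $6$ give the second term in \eqref{eq:rec}. Otherwise there is a bad $k$ such that $[-r,r]$ has vertical $+$ crossings below and above $D_{10t}(0,kt)$. The $-$ crossing must pass through this square. It therefore contains two arms of length $R/4$, one on each side of the vertical crossings.

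Condition on the square, on the leftmost vertical crossings and on everything to their left. The right arm now faces a wall of color $+$. The wall consists of two arcs, and wiring them together changes probabilities by a factor at most $4$. The impurity and the fact that the arcs lie to the right of the line $-r$ can only hinder the arm. So its conditional probability is at most $C\pi(11t,R/5)$. Repeating the argument for the left arm and using Lemma~\ref{th:wall}(1), we obtain \eqref{eq:rec}.

Now let $\eta\le1/100$. Say that $(r,x)$ is \emph{admissible} if $\gp(r,2t)\le xt/r$ for $t=x^{-\eta}r$. By Lemma~\ref{th:soft} there are admissible pairs with $x$ as small as we wish. For such a pair, \eqref{eq:rec} gives
\begin{equation}\label{eq:rec2}
\gp(R,T)\le\tfrac12\,x^{1-3\eta}\,r\,T/R^2\qquad\text{for }\ 100t\le R\le x^{-0.3}r,\quad R\le T\le x^{-0.1}R .
\end{equation}
In particular $(x^{-1/4}r,\,x^{5/4-3\eta})$ is admissible. Along the resulting sequence of pairs, $xr^{1-12\eta}$ is constant, and the ranges of $R$ in \eqref{eq:rec2} cover a half-line. So $\gp(R,T)\le TR^{-2+16\eta}$ for large $R$ and $R\le T\le R^{1.02}$. For larger $T$ use a union bound over the bad indices, with $r=R/2$ and $t=R^{1.01}$. Since $\eta$ is arbitrary, this proves the first bound in \eqref{eq:imp}. It is uniform in $\gamma$ by monotonicity.

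For the second bound, single out one or three central columns, including the impurity, so that the columns next to them have color $-$. As far as the color $-$ is concerned, the two sides dominate two independent pure systems with walls of color $+$. Let $X$ and $X'$ be the corresponding sets of Lemma~\ref{th:wall}(2), with the colors exchanged and $x=r/10$, shifted in time by $r/2$. They intersect with probability at least
\[
\sum_k\mathrm{Prob}(\min X=k)^2\ge c/(r\log^4r).
\]
When they do, a connection through the central columns costs a constant. Extending the two paths to the lines $\pm r$ costs another constant, by (RSW).
\qed

\section{Effective potentials and the proof of the main result}\label{sec:pot}

\subsection{Potentials that fit an interval}
A \emph{potential} is a function $W$ on an integer interval whose \emph{steps} $(-1)^i(W(i+1)-W(i))$ are all positive. For a free fermion chain the relevant steps would be $\log(1/J_i)$. We set
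\[
\sR^s(I)=\max_{x\le y\text{ in }I}s\,\big(W(y)-W(x)\big),\qquad u(a,b)=\max_{x\text{ between }a\text{ and }b}(-1)^a\big(W(a)-W(x)\big).
\]
For $a\ne b$, let $\cA(a,b)$ be the event that $(a,0)$ is joined to the line $b$ by a path that stays between the lines $a$ and $b$. This path must have the color of the column adjacent to $a$ on the side of $b$, which we call the color of $\cA(a,b)$.

\begin{definition}
We say that $W$ \emph{$K$-fits} the interval $\Lambda$ if the following hold for every $I=[a,b]\subset\Lambda$.
\begin{enumerate}[leftmargin=*,label=\textup{(F\arabic*)}]
\item $\mu^s_{I\times[-t,2t]}(H^s(I,t))\le t\,e^{-\sR^{-s}(I)+K}$ for $s=\pm$ and $t\ge e^K$.
\item $\mu^{-s}_{I\times[0,t]}(H^s(I,t))\ge1/2$ for $s=\pm$ and $t\ge e^{\sR^{-s}(I)+K}$.
\item $|\log\mu^s_I(\cA(a,b))+u(a,b)|\le K$ for $s=\pm$, and likewise for $\cA(b,a)$ and $u(b,a)$.
\end{enumerate}
We denote by $K(\Lambda)$ the least integer $K\ge1$ such that some potential $K$-fits $\Lambda$.
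\end{definition}

For $a<b$ even, put $V(a,b)=\log\mu^+_{[a,b]}(\cA(a,b))-\log\mu^-_{[a,b]}(\cA(b,a))$. This variable depends only on the couplings in $[a,b]$. Its law is symmetric, because the reflection of $[a,b]$ exchanges the colors. If $W$ $K$-fits $[a,b]$, then (F3) gives
\begin{equation}\label{eq:V}
|W(b)-W(a)-V(a,b)|\le2K .
\end{equation}
The step of a single column is determined by (F1) and (F2) up to $2K+1$. Therefore
\begin{equation}\label{eq:pin}
W\text{ and }W'\text{ both $K$-fit }I\quad\Longrightarrow\quad\osc_I(W-W')\le10K .
\end{equation}
Conversely, if $W$ $K$-fits $I$, then any potential $W'$ fits $I$ with error $K+\osc_I(W-W')$.

Suppose that both end columns of $U=[a,b]$ have color $s$. Let $\theta(U,t)$ be the probability, under $\mu^{-s}_{U\times[-t,t]}$, that an $s$-path joins $(a,0)$ to $(b,0)$. If $U$ consists of two such intervals $U_1$ and $U_2$ separated by one column, then by FKG
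\begin{equation}\label{eq:concat}
\theta(U,t)\ge c\,\theta(U_1,t)\,\theta(U_2,t)\qquad(t\ge1).
\end{equation}

\begin{lemma}\label{th:pass}
Let $W$ $K$-fit $U=[a,b]$, let $s$ be the color of $\cA(a,b)$, and let $\log t\ge\sR^{-s}(U)+K$. Under any boundary condition, $\cA(a,b)$ occurs inside $U\times[-t,t]$ with probability at least $\frac14e^{-u(a,b)-K}$. If both end columns have color $s$, then $\theta(U,t)\ge\frac1{64}e^{-u(a,b)-u(b,a)-2K}$.
\end{lemma}

\noindent\emph{Proof.}
By (F2), both halves of the box have horizontal $s$-crossings with probability at least $1/4$. Between the highest and the lowest crossing, the measure is more favorable to $s$ than $\mu^{-s}_U$. It suffices to reach one of these two crossings or the line $b$, so (F3) gives the first claim.

By time reflection we may require, at the cost of a factor $2$, that the path ends at a nonnegative time. Such a path from $(a,0)$ meets any such path from $(b,0)$. The second claim follows by FKG.
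\qed

\medskip
From now on $\ell=2\lceil1/(2p)\rceil$ and $\lambda=\log\ell$. The intervals $[j\ell,(j+1)\ell]$ are called \emph{blocks}. If $U$ is pure and $|U|\le\ell$, then (RSW) in $O(\lambda)$ rectangles gives $\theta(U,\ell)\ge e^{-C\lambda}$. Let $\mathfrak n(I)$ be $1+|I|/\ell$ plus the number of impurities in $I$. By \eqref{eq:concat} we obtain the rough bounds
\begin{equation}\label{eq:rough}
\theta(I,\ell)\ge e^{-C\lambda\,\mathfrak n(I)}\qquad\text{and}\qquad K(I)\le C\lambda\,\mathfrak n(I).
\end{equation}
For the second one, take the potential whose steps are all equal to $1$.

Starting from this potential, add $\lambda$ to the step of column $i$ for each $i$ with $J_i<1$, and add $\lambda$ to the step of column $i+1$ for each $i$ with $J_i>1$. Call the result $W^0$. It jumps by $+\lambda$ or $-\lambda$ at each impurity, according to the color that the impurity favors.

\begin{proposition}\label{th:start}
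There is $C_1$ such that, for every $m$, the probability that $W^0$ $C_1\lambda$-fits $[0,m\ell]$ tends to one as $p\to0$.
\end{proposition}

Let $k_\Gamma(I)$ be the largest $k$ for which there are $x_0<\dots<x_k$ in $I$ such that the increments $W(x_j)-W(x_{j-1})$ alternate in sign and have modulus at least $\Gamma$. We say that $W$ is \emph{$(\Gamma,r_0,r)$-regular} if $\osc_IW\le\Gamma/4$ whenever $|I|\le r_0$, and $k_\Gamma(I)\ge10$ whenever $|I|\ge r$. The next statement is deterministic.

\begin{proposition}\label{th:step}
There is $C_2$ with the following property. Let $W$ be $(\Gamma,r_0,r)$-regular on $\Lambda$, with $4\le r_0\le r\le|\Lambda|$. Put $N=|\Lambda|/r_0$ and assume that $\max(10,\log\Gamma)\le K\le\Gamma/(C_2N)$.
\begin{enumerate}[leftmargin=*]
\item If $W$ $K$-fits every subinterval of length at most $r$, then $K(\Lambda)\le C_2(K+N)$.
\item If $\Lambda$ is the union of at most $50$ consecutive intervals, each of which $W$ $K$-fits, then $K(\Lambda)\le C_2\,\Gamma r/r_0$.
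\end{enumerate}
\end{proposition}

\subsection{The multiscale induction}
Part (1) of Proposition~\ref{th:step} improves the error but tolerates no exceptional interval. Part (2) tolerates a few, at the price of a larger error. Combining them gives the following result.

\begin{proposition}\label{th:BM}
For $p$ small there is $\sigma>0$, with $\sigma\sim\sqrt p\log(1/p)$ as $p\to0$, such that the following holds for large $L$. There is a random walk $\overline W$, linearly interpolated between the multiples of some $d\asymp L^{0.97}$, whose increments are IID and symmetric, with variance $(1+o(1))\sigma^2d$ and fourth moment $O(d^2)$. With probability at least $1-L^{-10}$, some potential $W$ $L^{0.41}$-fits $[0,L]$ and satisfies $\max|W-\overline W|\le L^{0.49}$.
\end{proposition}

\noindent\emph{Proof.}
Write $K_m=K([0,m\ell])$ and $V_m=V(0,m\ell)$. We prove by induction on $m$ that
\begin{equation}\label{eq:ind}
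\bbP\big(K_m>2C_1\lambda\,m^{0.4}\big)\le m^{-20}.
\end{equation}
The induction step will work for $m\ge m_0$, where $m_0$ does not depend on $p$, provided $p$ is small. Proposition~\ref{th:start} then gives \eqref{eq:ind} for $m<m_0$ when $p$ is small enough. So assume \eqref{eq:ind} below $m$.

\smallskip
\emph{Step 1: moments.}
By \eqref{eq:ind}, \eqref{eq:rough} and H\"older's inequality, $\|K_n\|_4\le C\lambda n^{0.4}$ for $n<m$. For $2n<m$, the variable
\[
V(0,2n\ell)-V(0,n\ell)-V(n\ell,2n\ell)
\]
is centered, and by \eqref{eq:V} it is bounded by $6K_{2n}$. Decompose $V_{2^j}$ along the dyadic tree. The terms of each level are independent, so for $2^j<m$
\[
\|V_{2^j}\|_4\le C\sum_{i\le j}2^{(j-i)/2}\lambda2^{0.4i}\le C\lambda2^{j/2}.
\]
In the same way $v_j=\|V_{2^j}\|_2/(\lambda2^{j/2})$ satisfies $|v_j-v_{j-1}|\le C2^{-j/10}$. For fixed $j_0$, Proposition~\ref{th:start} and \eqref{eq:V} give $v_{j_0}=1+O(2^{-j_0/2})+o(1)$ as $p\to0$, with uniform integrability supplied by \eqref{eq:rough}. Hence
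\begin{equation}\label{eq:var}
|v_j-1|\le C2^{-j_0/10}+o(1)\qquad\text{for }2^{j_0}\le2^j<m .
\end{equation}
Fix $j_0$ large. By symmetry and the Paley--Zygmund inequality, each of the events $\pm V_{2^j}\ge c\lambda2^{j/2}$ then has probability at least $c$.

\smallskip
\emph{Step 2: a good event.}
Let $A$ be the largest power of two not exceeding $m^{1/2000}$, and let $m_1=\lfloor m^{0.1}\rfloor$. An \emph{$n$-cell} is an interval $[in\ell,(i+1)n\ell]$. An $A^j$-cell is \emph{wild} if $j\ge1$ and $|V|>\lambda A^{1+j/2}$ on it. This has probability at most $CA^{-4}$. By independence, the following hold in $[0,m\ell]$ with probability at least $1-m^{-20}$.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item Call a union of $m_1$ consecutive blocks \emph{bad} if $K>2C_1\lambda m_1^{0.4}$ on it. There are no $22$ disjoint bad intervals. The probability of the contrary is at most $(m\,m_1^{-20})^{22}\le Cm^{-22}$.
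\item Each block contains at most $A$ impurities. For $A^j<m$, at most $C$ out of any $A$ consecutive $A^j$-cells are wild.
\item For each power of two $n\in[m_1/A^2,m)$, any $A/10^4$ consecutive $n$-cells include ten on which $V$ is alternately at least $c\lambda\sqrt n$ and at most $-c\lambda\sqrt n$.
\end{enumerate}
We work on this event. The number of levels $j$ is bounded. So by (b) any union of $n<m$ consecutive blocks can be partitioned into at most $CA$ cells that are not wild. Use \eqref{eq:V} on these cells, and \eqref{eq:pin} and \eqref{eq:rough} on incomplete blocks. If $W$ $K$-fits $I$ and $|I|\le n\ell$, we get
\begin{equation}\label{eq:osc}
\osc_IW\le CA\big(\lambda A\sqrt n+K\big).
\end{equation}

For $m_1/2\le n\le m$ put
\begin{equation}\label{eq:par}
\Gamma=\lambda\sqrt n/A,\qquad r=n\ell,\qquad r_0=r/A^8 .
\end{equation}
Suppose that each interval of length at most $r$ is a union of at most $50$ intervals that $W$ $K$-fits, with $K\le\Gamma/A^{10}$. Then $W$ is $(\Gamma,r_0,r)$-regular. This follows from \eqref{eq:osc}, and from (c) applied to cells of length between $r/(2A)$ and $r/A$.

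\smallskip
\emph{Step 3: stretches without bad intervals.}
Remove a maximal family of disjoint bad intervals. This splits $[0,m\ell]$ into at most $43$ pieces. By \eqref{eq:rough}, the pieces with at most $m_1$ blocks have $K\le C\lambda Am_1$.

Consider one of the longer pieces, which contains no bad interval. Suppose that all its subintervals of length at most $n\ell$ have $K\le K_*$. This is true for $n=m_1/2$ and $K_*=C\lambda m^{0.04}$. Take a subinterval $\Lambda$ with $n\ell\le|\Lambda|\le An\ell$. Cut it into intervals of length $n\ell$ and a remainder, and concatenate their potentials. By \eqref{eq:pin}, the result $21K_*$-fits every subinterval of length at most $n\ell$.

Proposition~\ref{th:step}(1) applies with the parameters \eqref{eq:par} and $N\le A^9$, because $\Gamma/A^{10}\ge c\lambda m^{0.0445}$. It gives $K(\Lambda)\le CK_*$. A bounded number of such steps exhausts the piece, which therefore has $K\le C\lambda m^{0.04}$.

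\smallskip
\emph{Step 4: gluing.}
Concatenate the potentials of all the pieces, and take $n=m^{0.76}$ in \eqref{eq:par}. We have $K=C\lambda Am^{0.1}$ and $N=A^8m^{0.24}$, so $NK=o(\Gamma)$. Proposition~\ref{th:step}(2) gives $K_m\le C\lambda A^7m^{0.38}$, which is less than $2C_1\lambda m^{0.4}$ for large $m$. This proves \eqref{eq:ind}.

\smallskip
\emph{Step 5: conclusion.}
The limit $v=\lim_jv_j$ exists, and by \eqref{eq:var} it tends to one as $p\to0$. Set $\sigma=v\lambda/\sqrt\ell$. Now fix $p$, choose $d=2^j\ell\asymp L^{0.97}$, and give $\overline W$ the increments $V(id,(i+1)d)$. Apply the above with $m=\lceil L/\ell\rceil$, and normalize $W(0)=0$. By \eqref{eq:V}, $W-\overline W$ is $O(L^{0.44})$ at the multiples of $d$. By \eqref{eq:osc}, the oscillation of $W$ between two consecutive multiples is $O(L^{0.486})$.
\qed

\subsection{Divisions and gates}
A \emph{division} of $I=[a,b]$ is a sequence $z_0<\dots<z_k$ in $I$, of alternating parities, with the following property. Setting $z_{-1}=a$ and $z_{k+1}=b$, each even $z_j$ is a minimum and each odd $z_j$ is a maximum of $W$ on $[z_{j-1},z_{j+1}]$, for $0\le j\le k$.

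The division cuts $I$ into $k$ \emph{slopes} and two \emph{end pieces}, which may be empty. A piece has color $+$ if it lies to the right of a minimum or to the left of a maximum, and color $-$ otherwise. The \emph{height} of a piece is the oscillation of $W$ on it. The \emph{backtrack} of a piece $U$ of color $s$ is $\sR^{-s}(U)$. The backtrack of the division is the largest backtrack of its pieces.

Suppose that $\Gamma_1\le\Gamma_2$ and $k_{\Gamma_1}(I)=k_{\Gamma_2}(I)=k$. Then there is a division with $k$ slopes such that
\begin{equation}\label{eq:div}
\text{slope heights}\ge\Gamma_2,\qquad\text{backtrack}<\Gamma_1,\qquad\text{heights of the end pieces}<\Gamma_1 .
\end{equation}
To see this for $k\ge1$, choose among the sequences that realize $k_{\Gamma_2}$ one with the largest sum of absolute increments. A violation of \eqref{eq:div} would allow us to lengthen it at level $\Gamma_1$. For $k=0$ take a minimum of $W$.

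A \emph{gate} consists of one path in each nonempty piece, of the color of that piece. For some common time $t$, the path of a slope joins $(z_{j-1},t)$ to $(z_j,t)$. The path of an end piece joins its inner endpoint, at time $t$, to the outer line. A gate is thus a curve across $I$, and an $s$-path can cross it only by meeting one of its parts of color $s$. We write $\gep_K=\exp(-e^{10K})$.

\begin{lemma}\label{th:gate}
Let $W$ $K$-fit $I$, with $K\ge10$ and $\osc_IW\le e^{3K}$. Take a division with $k$ slopes and backtrack $\rho$, and let $\log t\ge\rho+14(k+2)K$.
\begin{enumerate}[leftmargin=*]
\item Under any boundary condition, $I\times[0,t]$ contains a gate with probability at least $1-\gep_K$.
\item If $k=1$, $z_1=b$, and $a$ and $z_0$ are even, then $\cA(a,b)$ occurs inside $I\times[-t,t]$ with $\mu^-_I$-probability at least $\frac12e^{-u(a,b)-K}$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.}
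Divide time into layers of duration $2e^{\rho+K}$. The values of $u$ at the division points vanish. So by Lemma~\ref{th:pass}, in each layer each path of a gate exists with conditional probability at least $e^{-7K}$. There are at least $e^{7(k+2)K+10K}$ layers, and (1) follows.

For (2), suppose that there are gates during $[-t,0]$ and during $[0,t]$. A $+$ path from $(a,0)$ to the line $b$ either stays between them or meets one of their $+$ parts, and these end on the line $b$. Now use (F3) and (1).
\qed

\subsection{Proof of Theorem~\ref{th:main}}
Take $W$ and $\overline W$ from Proposition~\ref{th:BM}. By Donsker's theorem $W(L\,\cdot)/(\sigma\sqrt L)$ converges in law to $\tB$. The behavior of $\sigma$ is part of that proposition.

\smallskip
\emph{The gap and the correlation.}
Let $I=[0,L]$. By (F1) and \eqref{eq:gapup}, and by (F2) and \eqref{eq:gaplow}, we have $-\log\Delta_L=\sR^+(I)+O(L^{0.41})$ with probability tending to one.

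By \eqref{eq:rep}, $\frac43C_L$ is the probability that a $+$ path joins $(0,0)$ to $(L,0)$. Let $x<y$ realize $\sR^+(I)$. The path implies both $\cA(0,x)$ and $\cA(L,y)$, which live in disjoint strips. So (F3) gives
\[
-\log C_L\ge\big(W(0)-W(x)\big)+\big(W(y)-W(L)\big)-O(L^{0.41}).
\]
The points $x,y$ form a division of $I$. For Brownian motion its backtrack $\rho$ is almost surely smaller than $\sR^+$. So with probability tending to one we may use $\log t=(\rho+\sR^+(I))/2$ in Lemma~\ref{th:gate}(2), for both $\cA(0,y)$ and $\cA(L,x)$.

By (F1), $[x,y]\times[-t,t]$ has a vertical $+$ crossing with probability at least $1/2$, and such a crossing joins the two paths. By FKG,
\[
-\log C_L=\sR^+(I)-\big(W(L)-W(0)\big)+O(L^{0.41}).
\]
This proves (1).

\smallskip
\emph{The susceptibility.}
Put $\Gamma=\log\beta$. By \eqref{eq:rep} we must show that the mean density of winding loops is asymptotic to $\sigma^2/\Gamma^2$. Let $g_h(M)$ be the mean of $k_h([0,M])$ for the function $\sigma\tB$. The $h$-extrema of $\sigma\tB$ form a renewal process with mean spacing $h^2/\sigma^2$ \cite{NP}, so $g_h(M)/M\to\sigma^2/h^2$ as $M\to\infty$.

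Fix $\eta>0$. Consider a slope, fitted with error $o(\Gamma)$, that has height at least $(1+\eta)\Gamma$ and backtrack at most $(1-\eta)\Gamma$. Whatever happens outside it, the slope contains a winding circuit of its own color with probability $1-o(1)$. To see this, cover the time circle by eight overlapping windows of duration $\beta/4$. Use (F1) for a vertical crossing of each window, and (F2) repeatedly for a horizontal crossing of each overlap.

For the lower bound, cut the chain into intervals of length $M\Gamma^2$. In each of them $k_{(1-\eta)\Gamma}=k_{(1+\eta)\Gamma}$ with a probability that tends to one as $\beta\to\infty$ and then $\eta\to0$. In that case \eqref{eq:div} provides $k_\Gamma$ slopes as above. Circuits of opposite colors are separated by winding loops. By Fatou's lemma, the lower limit of $\Gamma^2$ times the density is at least $(g_1(M)-1)/M$. Now let $M\to\infty$.

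For the upper bound, cover the chain by windows of length $L=\Gamma^{2.01}$. Give each window two margins of length $\Gamma^{2.005}$, and let the central parts tile the chain. An interval of length $\Gamma^2$ contains a slope as above with probability bounded away from zero, independently for disjoint intervals. So, except with probability $O(\Gamma^{-10})$, both margins of a window contain winding circuits. In that case every winding loop that meets the central part stays inside the window.

Apply \eqref{eq:div} to the window with $\Gamma_1=\Gamma_2=(1-\eta)\Gamma$. Since $L^{0.49}=o(\Gamma)$, the number $k$ of slopes is at most $\bar k$, the value of $k_{(1-2\eta)\Gamma}$ for $\overline W$. We have $\bar k\le L/d+1$, hence $(k+2)L^{0.41}=o(\Gamma)$, and Lemma~\ref{th:gate}(1) provides a gate. A loop can cross the gate only at one of its $k+1$ junction points. So the window contains at most $\bar k+1$ winding loops. On the exceptional events we use the trivial bound $L+1$.

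The count $k_h$ is subadditive up to one when an interval is split. On an interval of length $M\Gamma^2$, the count for $\overline W$ converges in law to the Brownian one. It is uniformly integrable, because the successive times that the walk needs to move by $\Gamma/4$ are IID and of order $\Gamma^2$. So the upper limit of $\Gamma^2$ times the density is at most $(g_{1-2\eta}(M)+1)/M$. Let $M\to\infty$ and then $\eta\to0$.
\qed

\section{Coarse graining: the proofs of Propositions~\ref{th:start} and~\ref{th:step}}\label{sec:cg}

Exchanging the colors and reflecting the line, we see that (F1)--(F3) on $I=[a,b]$ reduce to four estimates:
\begin{itemize}[leftmargin=*]
\item (F1) for $s=-$, and (F2) for $s=+$;
\item the upper bound on $\mu^-_I(\cA(a,b))$ for $a$ odd, and the lower bound for $a$ even.
\end{itemize}
Each of them asserts that there are enough $+$ paths. We build these paths on a scaffold.

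\subsection{Comparison with an independent chain}
A \emph{scaffold} in $I$ has two time scales $\tau$ and $T$, where $T/\tau\ge100$ is an even integer. It contains disjoint intervals $P_1<\dots<P_k$, called \emph{pillars}. The convex hull of $P_j\cup P_{j+1}$ is a \emph{span}. We may also include the hulls of $\{a\}\cup P_1$ and of $P_k\cup\{b\}$, called the \emph{end spans}.

Each pillar $P$ lies in an interval $B$, its \emph{band}, which overlaps no other pillar. Each band and each span lies in an interval $Q\subset I$, its \emph{envelope}, and each envelope overlaps at most $20$ others. Pillars and spans are the \emph{elements} of the scaffold. We denote their number by $n$. Each element carries a number $\zeta\ge\log T+C_0$, where $C_0$ is a large constant, and $Z$ is the sum of these numbers. We require the following.
\begin{enumerate}[leftmargin=*,label=(S\arabic*)]
\item For each span $U$: $\ \mu^-_{Q\times[0,T]}(H^+(U,T))\ge Te^{-\zeta}$.
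\item For each pillar $P$:
\begin{gather*}
\mu^-_{Q\times[-2\tau,4\tau]}(H^-(B,2\tau))\le\tau e^{-\zeta},\qquad\mu^-_{P\times[-2\tau,4\tau]}(H^-(P,2\tau))\le Te^{-\zeta},\\
\mu^-_{P\times[-2T,4T]}(H^-(P,2T))\le\tfrac12 .
\end{gather*}
\item For each pillar $P$ and any boundary condition on $Q\times[0,\tau]$, the box $B\times[0,\tau]$ contains a \emph{link} with probability at least $1-e^{-Z^2}$. A link is a $+$ path that crosses $P$ horizontally and meets every vertical $+$ crossing of this box.
\end{enumerate}

The \emph{effective potential} $\hW$ starts from $0$. Reading the elements from left to right, it goes up by $\zeta$ at a pillar and down by $\zeta$ at a span. Let $\hR^+$ and $\hR^-$ be its largest rise and its largest drop, and let $\hW_*$ be its value just before $P_1$.

\begin{lemma}\label{th:scaffold}
\begin{enumerate}[leftmargin=*]
\item $\mu^-_{I\times[-t,2t]}(H^-(I,t))\le t\,e^{-\hR^++Cn}$ for $t\ge10T$.
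\item If both end spans are present, then $\mu^-_{I\times[0,t]}(H^+(I,t))\ge1/2$ for $t\ge e^{\hR^-+Cn}$.
\item Let the left end span be present and let $a$ be odd. Suppose that $[a,x]$ overlaps no envelope other than that of this span. Given any configuration in $[a,x]\times[-T,T]$, the $\mu^-_I$-probability of $\cA(a,b)$ is at most $e^{-\max\hW+Cn}$.
\item Let the right end span be present. With $\mu^-_I$-probability at least $e^{-(\hW_*-\min\hW)-Cn}$, some horizontal $+$ crossing of $P_1\times[-T,T]$ is joined to the line $b$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.}
We start with an observation. Fix a box $\mathcal B$. Tilt the measure by a product of nonnegative factors, each of which is increasing or depends only on the outside of $\mathcal B$, except for at most $j$ factors with values in $[1/2,1]$. Condition on the outside of $\mathcal B$ and apply FKG. An increasing event in $\mathcal B$ then has tilted probability at least $2^{-j}$ times its $\mu^-_{\mathcal B}$-probability. A decreasing event has at most $2^j$ times its $\mu^-_{\mathcal B}$-probability.

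\smallskip
\emph{Spans.}
The \emph{window} $m$ is $[mT,(m+1)T]$. A span is \emph{open} in window $m$ if it has a horizontal $+$ crossing in this window and its pillars have vertical $+$ crossings during $[mT,(m+2)T]$. By (S1), (S2) and FKG, this has probability at least $Te^{-\zeta}/4$ given the outside of $Q\times[(m-2)T,(m+4)T]$.

We examine the pairs (span, window) one at a time. We \emph{mark} an open pair with an auxiliary probability $\vartheta\le1/2$, and we record only the marks. The likelihood of the record is a product of increasing factors and of factors $1-\vartheta\mathbf 1_{\text{open}}$. Only boundedly many of the latter involve the current box. By the observation, the current pair is open with conditional probability at least $cTe^{-\zeta}$. We can therefore choose $\vartheta$, as a function of the record, so that the marks are independent with probabilities $cTe^{-\zeta}/2$.

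\smallskip
\emph{Pillars.}
Next we examine the pairs (pillar, window), in increasing order of $m$. The \emph{test} $i$, for $i\tau\in[mT,(m+1)T)$, fails if the band has a horizontal $-$ crossing during $[i\tau,(i+2)\tau]$. We run the tests in order and stop at the first failure, in which case the pair is \emph{broken}. If the same pillar was broken in window $m-1$, we skip the first three tests.

Each passed test adds an increasing factor to the likelihood. Each broken pair adds just one decreasing factor, supported in a band during a time $2\tau$. Call the test $i$ \emph{crowded} if $Q\times[(i-2)\tau,(i+4)\tau]$ overlaps the support of one of these decreasing factors. A pair has boundedly many crowded tests.

By the observation and the first bound in (S2), an uncrowded test fails with conditional probability at most $C\tau e^{-\zeta}$. For a crowded test, the smaller box $P\times[(i-2)\tau,(i+4)\tau]$ still avoids all those supports. So the second bound in (S2) gives $CTe^{-\zeta}$. In total, the pair is broken with conditional probability at most $CTe^{-\zeta}$.

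\smallskip
\emph{The coupling.}
We can now couple the system with an independent chain of $n$ columns, one for each element. Pillars have color $+$ and Poisson cuts of rate $Ce^{-\zeta}$. Spans have color $-$ and Poisson cuts of rate $ce^{-\zeta}$. In this coupling every broken pair contains a cut, and every cut of a span lies in a window where the span is open.

We apply this over a time range of length at most $e^{CZ}$, staying at distance $6T$ from the top and the bottom of the box. By (S3), every band has a link in every interval $[i\tau,(i+1)\tau]$ of this range, except with probability $e^{CZ-Z^2}$. For $C_0$ large this is negligible in all four statements.

The \emph{node} of a pair (pillar, window) is the link in the interval that starts in the middle of the window. A passed test gives a vertical $+$ crossing of the band, and the links join consecutive ones. So two consecutive unbroken pairs of the same pillar have connected nodes. If a span is open, its pillars are unbroken and it connects their nodes. An open end span connects the node to the side of $I$. Hence every $+$ path of the independent chain whose ends lie on the sides, or at times in $T\bbZ$, gives a true $+$ path through the corresponding nodes.

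Statements (1), (2) and (4) now follow from Lemma~\ref{th:ising}. In (1) there is nothing to prove for $t>e^{CZ}$, and (2) is monotone in $t$. In (4) we restrict the time range by Lemma~\ref{th:pass}.

For (3), we omit the left end span during $[-4T,3T]$. The conditioning is then supported outside all the boxes that we use. In the independent chain, the first column has no cut during this period with probability at least $1/2$. So by Lemma~\ref{th:ising}, with those cuts removed, the $-$ cluster of this stretch reaches the right side with probability at most $e^{-\max\hW+Cn}$. By (F2), it leaves the time range with negligible probability. In the remaining case it is enclosed by a $+$ path from the left side to itself. The corresponding true path separates $(a,0)$ from the line $b$.
\qed

\medskip
Say that $W$ and $\hW$ are \emph{$\Theta$-close} if, after monotone reparametrizations, their linear interpolations differ by a constant up to an error $\Theta$. In the next statement we also allow a scaffold with no pillar and the single span $I$.

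\begin{cor}\label{th:crude}
Suppose that both end spans are present and that $W$ and $\hW$ are $\Theta$-close. Let $\zeta_0$ be the number carried by the first span. If $a$ is even, suppose also that a $+$ path joins $(a,0)$ to the right end of this span during $[-T,T]$ with $\mu^-_I$-probability at least $e^{-\zeta_0-\Theta}$. Then the four estimates hold for $W$ on $I$ with error $C(\Theta+n+\log T)$.
\end{cor}

\noindent\emph{Proof.}
The first three are Lemma~\ref{th:scaffold}(1)--(3), with $x=a$. For the last one, use FKG to combine the assumed path, the event of Lemma~\ref{th:scaffold}(4), and a vertical $+$ crossing of $P_1\times[-T,T]$. If there is no pillar, the two upper bounds are trivial, and the two lower bounds follow from (S1) and the assumption.
\qed

\subsection{Proof of Proposition~\ref{th:start}}
Let $\delta<1/10$. Suppose that $[0,m\ell]$ contains at most $1/\delta$ impurities, that their mutual distances are at least $\delta\ell$, and that all of them satisfy $|J_i-1|\ge\delta$. The probability of this event tends to one as $p\to0$ and then $\delta\to0$. We show that on it $W^0$ $C\lambda$-fits $[0,m\ell]$ for $p$ small, with $C$ independent of $\delta$ and $m$.

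Fix a subinterval $I$. Put $r=\delta\ell/10$, $\tau=\ell^{1+\delta}$ and $T=100\tau$. Each impurity $i$ that favors $+$ and is at distance at least $4r$ from the ends of $I$ gives a pillar, with
\[
P=B=[i-r,i+r],\qquad Q=[i-2r,i+2r],\qquad\zeta=(2-2\delta)\lambda .
\]
Proposition~\ref{th:imp} gives (S2). Any horizontal $+$ crossing of $P$ is a link. By (RSW) it is missing with probability at most $Ce^{-c\ell^\delta}$, which gives (S3).

Consider the span between two pillars, and let its envelope extend by $r$ on both sides. Suppose that it contains $j$ impurities favoring $-$. Cross each of them by the second bound in \eqref{eq:imp}, with the colors exchanged, and use (RSW) and FKG elsewhere. This gives (S1) with $\zeta=(1+j)(1+2\delta)\lambda$, for $p$ small.

For an end span we do the same, except that within distance $20r$ of an end of $I$ we use \eqref{eq:rough}. There are at most three impurities there. This gives (S1) with $\zeta=(C+j(1+2\delta))\lambda$. It also gives the path from $(a,0)$ required in Corollary~\ref{th:crude}.

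Up to errors whose sum is $O(\lambda)$, the potential $\hW$ rises by $2\lambda$ at each pillar and falls by $(1+j)\lambda$ between two pillars. The potential $W^0$ rises by $\lambda$ and falls by $j\lambda$. So they are $C\lambda$-close. Since $n\le3/\delta\le\lambda$ for $p$ small, Corollary~\ref{th:crude} completes the proof.
\qed

\subsection{Forgetting the initial and final conditions}
Let $\mu^{\mathrm{mix}}_B$ be the measure on the box $B$ that is wired for $+$ on the top and the bottom, and free for $+$ on the sides.

\begin{lemma}\label{th:mix}
In the setting of Lemma~\ref{th:gate}, let $E$ be an increasing event in $I\times[0,t']$ and let $B=I\times[-t,t'+t]$. Then $\mu^{\mathrm{mix}}_B(E)\le4^{k+3}\mu^-_B(E)+2\gep_K$.
\end{lemma}

\noindent\emph{Proof.}
Sample $\omega\sim\mu^-_B$ and $\omega'\sim\mu^{\mathrm{mix}}_B$ edge by edge, with common uniform variables and in an adaptive order. Then $\omega\le\omega'$. At each stage the unrevealed parts have random-cluster laws with the induced boundary conditions.

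Proceed upwards through the layers used in the proof of Lemma~\ref{th:gate}, and within a layer proceed piece by piece. In a $+$ piece, reveal from below the lowest path of the gate in $\omega$. In a $-$ piece, do the same in $\omega'$. Each such path is present in both configurations, and it is found with conditional probability at least $e^{-7K}$. If one of them is missing, reveal the whole layer and move to the next one. Do the same downwards from the top.

Except with probability $2\gep_K$, we obtain two common gates and nothing between them is revealed. The two boundary conditions induced on this region differ only in how the $+$ parts of the gates are wired to one another. There are at most $k+3$ such parts. So the ratio of the two conditional laws is at most $4^{k+3}$.
\qed

\begin{lemma}\label{th:loc}
Let $W$ $K$-fit $I$, with $K\ge10$ and $\osc_IW\le e^{3K}$. Suppose that $I$ has a division with backtrack $\rho$ and a single slope, of color $-$ and height $h$. If $\rho+50K\le\log t\le h$, then
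\[
\mu^-_{I\times[0,t]}\big(H^+(I,t)\big)\ge t\,e^{-h-CK}.
\]
\end{lemma}

\noindent\emph{Proof.}
Here $\sR^-(I)=h$. So by (F2), $H^+(I,e^{h+K})$ has $\mu^-_I$-probability at least $1/2$. Put $t'=t/4$. With probability at least $3/4$, every interval $[it',(i+1)t']$ within distance $t'$ of this time range contains a gate.

The $+$ parts of the gates are attached to the left or to the right side. Consider the crossing from its last visit to the left side or to a left part, until its next visit to the right side or to a right part. This portion crosses no gate. Together with the gates it gives a crossing within two consecutive intervals. By time invariance, $\mu^-_I(H^+(I,2t'))\ge ct'e^{-h-K}$. The measure $\mu^{\mathrm{mix}}_{I\times[-t',3t']}$ dominates $\mu^-_I$, so Lemma~\ref{th:mix} gives the result.
\qed

\subsection{Proof of Proposition~\ref{th:step}}
Let $w=C_3K$, where $C_3$ is a large constant, and take $C_2$ much larger than $C_3$. Regularity gives $k_{\Gamma/2}(\Lambda)\le N$. So $h\mapsto k_h(\Lambda)$ is constant on some interval $[\Gamma_1,\Gamma_1+9w]\subset[\Gamma/2,\Gamma]$. Fix a division of $\Lambda$ as in \eqref{eq:div}, with $\Gamma_2=\Gamma_1+9w$, and put $\tau=e^{\Gamma_1+w}$.

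An interval that contains at most $8$ division points has $k_\Gamma\le9$, so it is shorter than $r$. We have $\osc_\Lambda W\le N\Gamma\le e^{2K}$, and all the scaffolds below satisfy $Z\le C\Gamma^2$. So the lemmas above apply, and $\gep_K\le\exp(-\Gamma^{10})\le e^{-Z^2}$.

Suppose that $\log T$ exceeds $\log\tau$ and the relevant backtracks by at least $w$, and lies at least $w/2$ below the relevant heights. Inside a $K$-fitted interval we can then use the following \emph{rough elements}.
\begin{itemize}[leftmargin=*]
\item A $+$ slope of height $h$ is a pillar, with $B=Q=P$ and $\zeta=h-2K$. Condition (S2) follows from (F1), and (S3) from Lemma~\ref{th:gate}.
\item A span that contains exactly one $-$ slope, of height $h$, satisfies (S1) with $Q=U$ and $\zeta=h+CK$. This is Lemma~\ref{th:loc}.
\end{itemize}

\smallskip
\noindent\emph{Proof of \textup{(2)}.}
Take $\log T\in[\Gamma_1+2w,\Gamma_1+2w+1]$ and fix $I\subset\Lambda$. The pillars are the $+$ slopes that are contained in $I$ and in one of the given $50$ intervals. A span made of three consecutive slopes inside one of these intervals is a rough element.

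The other spans, including the end spans, are bounded in number and have total length at most $Cr$. Cut each of them into at most $Cr/r_0$ fitted intervals of length at most $r_0$, separated by single $-$ columns. Lemma~\ref{th:pass} and \eqref{eq:concat} give (S1) with $\zeta=C\Gamma r/r_0$. They also give the path from $(a,0)$.

The oscillation of $W$ on these spans is at most $C\Gamma r/r_0$, and $NK\le\Gamma$. So $W$ and $\hW$ are $C\Gamma r/r_0$-close, and Corollary~\ref{th:crude} gives (2).

\smallskip
\noindent\emph{Proof of \textup{(1)}.}
We first define the new potential. Take a slope of height $h$ that has three other slopes on each side, and assume by symmetry that its color is $-$. Let $B$ be the union of the three central slopes and $Q$ the union of all seven. Put
\[
\pi^\pm=\mu^\pm_{Q\times[-2\tau,4\tau]}\big(H^+(B,2\tau)\big).
\]
By Lemma~\ref{th:loc} and (F1), $\tau e^{-h-CK}\le\pi^-\le\pi^+\le2\tau e^{-h+K}$.

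The two outermost slopes of $Q$ have color $+$. By (F1), under $\mu^{\mathrm{mix}}$ both have vertical $+$ crossings with probability at least $1/4$. Between the outermost such crossings the boundary is entirely wired. So $\pi^+\le4\mu^{\mathrm{mix}}(H^+(B,2\tau))$, and Lemma~\ref{th:mix} gives
\begin{equation}\label{eq:sharp}
\pi^+\le C\pi^-,
\end{equation}
with a constant that does not depend on $K$.

Define $h'=\log(\tau/\pi^-)$, so that $|h'-h|\le CK$. Let $W'$ be obtained from $W$ by multiplying the steps in each such slope by $h'/h$. The difference $W'-W$ oscillates by at most $CK$ on each slope.

Such a slope can now serve as a \emph{sharp element}, with envelope $Q$ and $|\zeta-h'|\le C$.
\begin{itemize}[leftmargin=*]
\item If its color is $-$, it gives the span $B$. Condition (S1) follows by placing about $T/(6\tau)$ disjoint copies of the above box in a window.
\item If its color is $+$, it gives a pillar with band $B$. The first bound in (S2) is \eqref{eq:sharp} with the colors exchanged. The other two follow from (F1), because $T/\tau\ge e^w$. The $+$ part of a gate of $B$ is a link, which gives (S3).
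\end{itemize}

We claim that $W'$ $C(K+N)$-fits $\Lambda$. If $I=[a,b]$ contains at most $8$ division points, this follows from the hypothesis on $W$.

Otherwise, consider the two parts of $I$ that lie before the first division point and after the last one. Choose $\rho\in\{\Gamma_1,\Gamma_1+3w,\Gamma_1+6w\}$ so that neither of their heights is in $(\rho,\rho+3w)$. If one of these parts has height at least $\rho+3w$, add its other extremum to the division. We obtain a division of $I$ whose slopes have height at least $\rho+3w$. Its backtrack and the heights of its end pieces are at most $\rho$. Take $\log T\in[\rho+2w,\rho+2w+1]$.

We use rough elements for the first five and the last five slopes of $I$, and sharp elements for all the others. When we need an end span on a side where the outermost slope has color $+$, we drop that pillar. In this way each span contains exactly one $-$ slope, and the elements correspond to consecutive slopes. At most ten elements are rough. So the increments of $\hW$ differ from those of $W'$ by at most $C(K+N)$ in total.

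The slopes are higher than the backtrack and the end pieces, also for $W'$. Hence the values $\sR^\pm(I)$ for $W'$ are attained between division points. We can now check the four estimates.

\emph{Crossings.}
Lemma~\ref{th:scaffold}(2) gives (F2). Lemma~\ref{th:scaffold}(1) gives (F1) for $t\ge10T$. For $e^K\le t<10T$, a $-$ crossing must cross each of the $+$ slopes inside the largest rise. Let $h_1,\dots,h_j$ be their heights. By (F1) for $W$ and the Markov property, the probability is at most
\[
t\,e^{-h_1+K}\prod_{i=2}^j10Te^{-h_i+K}.
\]
Each of the $j-1$ slopes in between has height at least $\log T+w/2$. So the product is at most $t\,e^{-\sR^+(I)+CK}$, with $\sR^+(I)$ computed for $W'$.

\emph{The event $\cA(a,b)$.}
Let $x$ be the first point of the division of $I$ that has the parity of $a$. Then $u(a,b)=u(a,x)+u(x,b)$, up to $CK$ when we pass from $W$ to $W'$.

Let $a$ be odd. Then $\sR^-([a,x])\le\rho$. By (F2), a $-$ path from $(a,0)$ leaves $[a,x]\times[-T,T]$ through the top or the bottom with probability at most $2\gep_K$. By (F3), it reaches the line $x$ with probability at most $e^{-u(a,x)+K}$. Given the configuration in this box, Lemma~\ref{th:scaffold}(3) supplies the further factor $e^{-u(x,b)+C(K+N)}$.

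Let $a$ be even. Then $x$ is the left end of the first pillar $P_1$. By Lemma~\ref{th:gate}(2), $(a,0)$ is joined to the right end of $P_1$ during $[-T,T]$ with probability at least $\frac12e^{-u(a,x)-K}$. Use FKG to combine this with a vertical $+$ crossing of $P_1\times[-T,T]$ and with Lemma~\ref{th:scaffold}(4). We get $\mu^-_I(\cA(a,b))\ge e^{-u(a,b)-C(K+N)}$.

This completes the proof of Proposition~\ref{th:step}.
\qed

\appendix
\section{About the independent chain}\label{sec:ising}

\begin{lemma}\label{th:ising}
Consider $n$ columns with independent Poisson cuts of rates $e^{-\zeta_j}$, where $\zeta_j\ge2$. Then \textup{(F1)--(F3)} hold for this model, for the potential with steps $\zeta_j$ and with $K=Cn$. Moreover \textup{(F1)} holds for all $t\ge1$.
\end{lemma}

\noindent\emph{Proof.}
We compare with the quantum Ising chain
\[
-\sum_{j=1}^kh_j\sigma^x_j-\sum_{j=1}^{k-1}g_j\sigma^z_j\sigma^z_{j+1},
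\]
whose spins sit on the columns of color $s$. In its random-cluster representation \cite{AKN}, the $\sigma^z$ correlations are probabilities of $s$-connections. The conditional intensities of cuts lie in $[h_j,2h_j]$ and in $[g_j,2g_j]$ respectively. So the independent model lies stochastically between two Ising models whose parameters are within a factor $2$ of $e^{-\zeta_j}$. Their potentials differ from ours by at most $n$.

We use two consequences of the free fermion solution.
\begin{itemize}[leftmargin=*]
\item The gap $\Delta$ is twice the smallest singular value of the bidiagonal matrix with entries $h_j$ and $g_j$. It is the exact decay rate of the $\sigma^z$ correlations in imaginary time \cite{LSM}.
\item If $h_k=0$, then $\langle\sigma^z_1\sigma^z_k\rangle=\big(\sum_{j=0}^{k-1}\prod_{i\le j}(h_i/g_i)^2\big)^{-1/2}$ in the ground state \cite{P,IR}.
\end{itemize}

The entries of the inverse of the bidiagonal matrix are $\pm h_j^{-1}\prod_{j\le i<l}(g_i/h_{i+1})$. The largest modulus among them is $e^{\sR^s}$, computed for the Ising potential. Hence $\Delta=e^{-\sR^s+O(n)}$.

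Let $v(t)$ be the probability of a vertical $s$-crossing of duration $t$ in the independent model. Comparison with the larger Ising model gives $v(t)\le n^2e^{-t\Delta}$, which yields (F2) for the color $-s$. By independence, $v(jt)\le v(t)^j$. Comparing with the smaller Ising model and letting $j\to\infty$, we get $v(t)\ge e^{-t\Delta}\ge1-t\Delta$. This yields (F1) for the color $-s$.

For (F3), let $s$ be the color of $\cA(a,b)$. Removing a last column of color $s$ changes neither the event nor $u(a,b)$. So we may assume that the last column has color $-s$, and represent the line $b$ by a spin with $h_k=0$. The largest product in the second formula above is then $e^{2u(a,b)+O(n)}$, and (F3) follows.
\qed

\end{document}
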